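\documentclass{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\what}[1]{\widehat{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\la}[1]{{}^{#1}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\Hur}{\operatorname{Hur}}
\newcommand{\inv}{\operatorname{inv}}

\theoremstyle{definition}\newtheorem{defn}{Definition}[subsection]
\theoremstyle{remark}\newtheorem{remark}[defn]{Remark}
\newtheorem{example}[defn]{Example}
\theoremstyle{plain}\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
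\newtheorem{problem}[defn]{Problem}
\newtheorem*{thm*}{Theorem}

\title{Braid monodromy actions on solvable covers of curves:\\ a uniform Conway--Parker theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{The Problem}

Let $G$ be a finite group, and let $C = (C_1,\ldots,C_r)$ be a list of distinct nontrivial conjugacy classes. Given a smooth projective complex curve $X$ of genus $g$ and a vector $n = (n_1,\ldots,n_r)$ of positive integers, let $\Hur(X,n)$ be the Hurwitz space of connected $G$-covers of $X$ with $n_i$ branch points of class $C_i$. We call $n$ the \emph{type} of such a cover. Up to conjugation, a cover is described by a generating tuple of $G$ satisfying
$$[a_1,b_1]\cdots[a_g,b_g]\,c_1c_2\cdots c_{|n|} = 1.$$
The connected components of $\Hur(X,n)$ are the orbits of the braid group of $X$ on these tuples.

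Evaluating the left side in a suitable central extension of $G$ gives the \emph{lifting invariant}. It is constant on components and lies in a quotient $H_2(G,C)$ of the Schur multiplier. If the $C_i$ generate $G$ and all the $n_i$ are large enough, it is a complete invariant. This is the Conway--Parker theorem; see \cite{FV91,EVW12,Wood21} for genus 0 and \cite{Sam17,Lon19} for higher genus. The usual proof begins by finding many equal entries in a tuple by the pigeonhole principle, so it needs more branch points than there are elements in a conjugacy class.

\begin{problem}\label{problem} How many branch points does the Conway--Parker theorem need? Is there a bound in terms of the number needed to produce a connected $G$-cover at all, independent of the order of $G$?
\end{problem}

\subsection{Motivation}

Chen and Deligne \cite{CD17} consider elliptic curves with a single branch point. There the components of the moduli of $G$-covers are the $\SL_2(\ZZ)$-orbits on conjugacy classes of generating pairs of $G$, and they ask for a description of these orbits. For metabelian $G$ they prove that the stabilizers are congruence subgroups. They also observe that in their computed examples the orbits appear to be classified by the lift of the commutator to a Schur cover. For general $G$ the situation is much more complicated: every modular curve is dominated by such a component \cite{Asa01}, while some simple groups have generating pairs whose kernel is fixed by all of $\SL_2(\ZZ)$ \cite{CLT23}. One would like to know for which groups, and with how much ramification, a Schur cover tells the whole story.

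The dependence on $|G|$ is the main issue here. The results of \cite{CD17} come from a profinite group and apply at once to all of its finite quotients. Likewise, in Fried's modular towers \cite{Fr95} the number of branch points is fixed while the group grows. A threshold which grows with $|G|$ says nothing about the high levels of a tower. Good thresholds are known for particular families, such as transpositions in symmetric groups (Clebsch and Hurwitz), 3-cycles in alternating groups \cite{Fr10}, and dihedral groups \cite{CLP11}. The problem of bounding the stable range in general is raised in \cite{Sam17}.

For free groups there is a model to follow. Dunwoody \cite{Dun70} proved that if a finite solvable group is generated by $d$ elements, then all its generating $(d+1)$-tuples are Nielsen equivalent. We prove an analog for Hurwitz spaces.

\subsection{Overview of main results}

\subsubsection{Geometric statements}

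Our main result answers Problem \ref{problem} for all solvable groups, up to the value of an absolute constant.

\begin{thm*}[\ref{thm_main}, \ref{cor_hurwitz}] Let $G$ be a finite solvable group. Suppose that $\PP^1$ has a connected $G$-cover with $\delta_i\ge 0$ branch points of class $C_i$, and no others. Let $X$ be a curve of any genus, and let $n$ satisfy
$$n_i\ge 23\,\delta_i\quad\text{for all $i$},\qquad \sum_i n_i[C_i] = 0\quad\text{in $G^\ab$}.$$
Then the lifting invariant is a bijection $\pi_0(\Hur(X,n))\rightarrow H_2(G,C)$.

For an arbitrary finite group $G$ with solvable radical $\Rad(G)$, the same holds with $23$ replaced by $3\max(5,[G:\Rad(G)])+8$.
\end{thm*}

For instance, if a solvable group is generated by $d$ elements of a class which is closed under inversion, then $46d$ branch points of that class suffice. Classes with $\delta_i = 0$ need only occur once. Thus for covers of an elliptic curve with a 2-generated solvable group, and with any commutator as monodromy at the origin, 92 further branch points suffice. The constant 23 is surely not optimal, but it cannot be taken below 2 (Example \ref{ex_sharp}).

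Since the bound does not involve the order of the radical, it passes to the limit. For a profinite group with an open prosolvable subgroup, such as a compact $p$-adic Lie group or the group of a modular tower, a fixed number of branch points works at every level (Corollary \ref{cor_profinite}).

We do not describe the orbits for a single branch point on an elliptic curve and general solvable $G$. For metabelian $G$ we can, and the answer is the one suggested in \cite[\S5.2]{CD17}.

\begin{thm*}[\ref{thm_metabelian}] Two generating pairs of a finite metabelian group lie in the same $\SL_2(\ZZ)$-orbit, up to conjugation, if and only if their commutators lift to conjugate elements of a Schur cover.
\end{thm*}

\subsubsection{Group theory}

Let $Q$ be the monodromy tuple of the given cover of $\PP^1$. By the Conway--Parker theorem, two tuples with the same invariant become braid equivalent after adjoining many copies of $Q$. We remove these copies in two steps.

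The first step shows that, for solvable $G$, every generating tuple of type at least $6\delta$ is equivalent to $Q$ followed by a generating tuple (Proposition \ref{prop_split}). Following Dunwoody, we induct along a chief series. Modulo a minimal normal subgroup $N$ we already have a copy of $Q$, so in $G$ we have a group of branch points whose total monodromy lies in $N$. We move this group around the surface. Unlike a Nielsen move, this changes the rest of the tuple, and the resulting holonomy in $N$ is a \emph{quadratic} function of the path. A cocycle count in the spirit of Scott \cite{Sco77} shows that this function has large rank, and Weyl differencing shows that it is surjective (Proposition \ref{prop_push}). The correction uses no spare branch points, so nothing is lost in the induction. Lifting tuples through abelian chief factors also appears in \cite{GT11}, where the question is existence rather than equivalence.

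The second step is topological. Reserve three copies of $Q$. Any disc containing one of them and enough other branch points contains, by the first step, a smaller disc with monodromy $Q^4$. A connectivity argument for discs then lets us cancel four copies of $Q$ at the price of three (Proposition \ref{prop_cancel}).

\section{Notation and Conventions}

We write $[a,b] = aba^{-1}b^{-1}$ and $\la{h}x = hxh^{-1}$. Tuples are conjugated entrywise, and their concatenation is denoted by juxtaposition. Vectors of integers are compared coordinatewise. The largest solvable normal subgroup of a finite group $G$ is $\Rad(G)$.

The group $G$ always comes with a list $C_1,\ldots,C_r$ of conjugacy classes, whose indices we call \emph{colors}. A quotient of $G$ inherits the list. For this reason we allow repeated and trivial classes, except when the lifting invariant is involved. Except in \S\ref{ss_infinite}, $G$ is finite.

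\section{Preliminaries on Hurwitz systems}

\subsection{Systems and moves}\label{ss_systems}

\begin{defn} A \emph{site} is either a \emph{puncture}, meaning a color $i$ together with an element $c\in C_i$, or a \emph{handle}, meaning a pair $(a,b)\in G^2$. Its \emph{boundary} is $\partial c = c$, respectively $\partial(a,b) = [a,b]$. A \emph{system} $x$ is a finite sequence of sites. Its \emph{genus} is the number of handles, its \emph{type} is the vector counting the punctures of each color, and $\partial x$ is the ordered product of the boundaries of its sites. We write $\langle x\rangle$ for the subgroup generated by its entries, and call $x$ \emph{generating} if $\langle x\rangle = G$. A \emph{block} is a system of genus 0. A block $u$ is \emph{neutral} if $\partial u = 1$.
\end{defn}

Let $\Sigma$ be a compact connected oriented surface of genus $g$ with one boundary circle, on which we place the base point. Fix a standard basis of $\pi_1(\Sigma)$, and let $P$ be a finite set of colored interior points. A \emph{geometric basis} of $\pi_1(\Sigma-P)$ is a free basis arranged in sites, such that
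\begin{itemize}
\item the product of the boundaries of the sites is the boundary loop;
\item the puncture sites are conjugate to small positive loops around the points of $P$, one for each point;
\item the handle sites, in order, map to the fixed basis of $\pi_1(\Sigma)$.
\end{itemize}
By the Dehn--Nielsen--Baer theorem and the Birman exact sequence \cite{FM12}, the color-preserving braid group of $\Sigma$ acts transitively on the geometric bases with a given pattern of handles and colors.

We call two systems \emph{equivalent}, and write $x\sim x'$, if they are the values of one homomorphism $\pi_1(\Sigma-P)\rightarrow G$ on two geometric bases. Thus equivalence classes are braid orbits. Equivalence preserves genus, type, $\partial x$ and $\langle x\rangle$. It is compatible with concatenation, and an equivalence in a quotient of $G$ lifts to $G$ by making the same change of basis.

\begin{lemma} Let $u$ be a block with $\nu = \partial u$, and let $s$ be a site. Then
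\begin{align*}
u\,s &\sim (\la{\nu}s)\,u, \tag{M1}\\
u\,s &\sim s\,(\la{(\partial s)^{-1}}u), \tag{M2}\\
u\,(a,b) &\sim (\nu a,b)\,(\la{b}u), \tag{M3}\\
u\,(a,b) &\sim (a,a^{-1}\nu ab)\,(\la{a^{-1}}u). \tag{M4}
\end{align*}
\end{lemma}
\begin{proof} If $u$ is a single puncture, each substitution is invertible, preserves the boundary word, conjugates the punctures, and does not change the handles modulo the punctures. So it takes geometric bases to geometric bases. In general, move the punctures of $u$ one at a time, starting from the right.
\end{proof}

In (M1) we say that $u$ passes \emph{over} $s$, and in (M2) that it passes \emph{under} $s$. Both can also be done from right to left. In either direction, whatever is on top is unchanged.

\begin{lemma}\label{lemma_neutral} A neutral block $u$ commutes with every site up to equivalence, and $uy\sim(\la{h}u)y$ for every system $y$ and every $h\in\langle y\rangle$.
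\end{lemma}
\begin{proof} The first claim is (M1). The moves (M2)--(M4) then conjugate $u$ by any entry of $y$ or its inverse, without changing $y$.
\end{proof}

From now on we fix a neutral generating block $Q$, and denote its type by $\delta$.

\subsection{The lifting invariant}

Assume here that the $C_i$ are distinct and nontrivial. Let $\wt{G}\rightarrow G$ be a Schur cover, with kernel $H_2(G,\ZZ)$. Let $\wt{G}_C$ be its quotient by the commutators $[\tilde h,\tilde c]$ of lifts of commuting elements $h\in G$ and $c\in\bigcup C_i$. This is a central extension of $G$ with the same abelianization, and its kernel is denoted $H_2(G,C)$. Choose a conjugacy class $\wt{C}_i\subset\wt{G}_C$ above each $C_i$. It maps bijectively onto $C_i$.

Given a system $x$, lift its punctures to the $\wt{C}_i$ and its handles arbitrarily. The boundary $\inv(x)\in\wt{G}_C$ of the lifted system is the \emph{lifting invariant}. It is the monodromy around $\partial\Sigma$ of any lift of the homomorphism $\pi_1(\Sigma-P)\rightarrow G$ with local monodromy in the $\wt{C}_i$. Hence it is invariant under equivalence, and indeed under the color-preserving mapping class group. It is multiplicative under concatenation, and $\inv(Q)$ is central. If $x$ has type $n$, then $\inv(x)$ lies in
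$$\mathcal{I}(n) := \Big\{\gamma\in\wt{G}_C \;:\; \gamma \text{ has image } \textstyle\sum_i n_i[C_i] \text{ in } G^\ab\Big\}.$$

We use the Conway--Parker theorem in the following form, due to Ellenberg, Venkatesh and Westerland; see \cite[\S\S2--3]{Wood21}.

\begin{thm}\label{thm_CP} Suppose that the $C_i$ generate $G$. If every $n_i$ is sufficiently large, then $\inv$ is a bijection from the equivalence classes of generating blocks of type $n$ to $\mathcal{I}(n)$.
\end{thm}

We need a version which allows handles, and colors that do not occur in $Q$.

\begin{prop}\label{prop_stable} Fix a genus $g$ and a type $n$ with all $n_i\ge 1$.
\begin{itemize}
\item[(a)] If $x,x'$ have genus $g$, type $n$ and the same invariant, then $Q^kx\sim Q^kx'$ for all large $k$.
\item[(b)] If $\gamma\in\mathcal{I}(n)$ and $k$ is large, there is a generating system of genus $g$, type $n+k\delta$ and invariant $\inv(Q)^k\gamma$.
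\end{itemize}
\end{prop}
\begin{proof} Call a color $i$ \emph{rare} if $\delta_i = 0$, and fix $c_i\in C_i$ for each rare color. Let $v$ be the system made of $g$ handles $(1,1)$, followed by $n_i$ copies of $c_i$ for each rare $i$.

A copy of $Q$ can be moved next to any site, and any of its entries $q$ can then be passed over the others to reach that site. By (M1) we can use $q$ to conjugate a rare puncture. By (M3) we can use it to replace $(a,b)$ by $(qa,b)$, and by (M4) to replace $(1,b)$ by $(1,qb)$. Afterwards we pass the used copy of $Q$ under everything to the right end, which changes no other site. Every element of $G$ is a product of entries of $Q$. So for large $k$ we have $Q^kx\sim vu$ and $Q^kx'\sim vu'$, where $u,u'$ are generating blocks without rare colors.

Let $\wt{G}^+$ and $\inv^+$ be defined like $\wt{G}_C$ and $\inv$, using only the colors which are not rare and lifts lying above the $\wt{C}_i$. The kernel of $\wt{G}^+\rightarrow\wt{G}_C$ is central, and is generated by the elements $[\tilde h,\tilde c_i]$ with $i$ rare and $h$ centralizing $c_i$. The invariants $\inv^+(u)$ and $\inv^+(u')$ differ by an element of this kernel.

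Use $j$ more copies of $Q$ to conjugate one puncture $c_i$ of $v$ by such an $h$. This gives $Q^jvu\sim vu''$. Performing the same moves in $\wt{G}^+$ multiplies the lift of $c_i$ by $[\tilde h,\tilde c_i]$ and preserves the total boundary. Hence $\inv^+(u'') = [\tilde h,\tilde c_i]^{-1}\inv^+(Q^ju)$. After increasing $k$ we may therefore assume $\inv^+(u) = \inv^+(u')$, and (a) follows from Theorem \ref{thm_CP}.

For (b), lift $\inv(v)^{-1}\inv(Q)^k\gamma$ to $\wt{G}^+$, realize it by a generating block $u$ using Theorem \ref{thm_CP}, and take $vu$.
\end{proof}

\section{Some point-pushing calculus}\label{section_calculus}

Throughout this section $N$ is an abelian minimal normal subgroup of $G$, and a bar denotes the image in $\ol{G} = G/N$. Thus $N$ is an irreducible $\FF_p[\ol{G}]$-module for some prime $p$. We write it additively when computing inside $N$, and dimensions are taken over $\FF_p$. We consider a system $uy$, where $u$ is a block and
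\begin{equation}\label{eq_setting}
\nu := \partial u\in N,\qquad \langle\ol{y}\rangle = \ol{G}.
\end{equation}

\subsection{Parabolic cocycles}

Let $V$ be an $\FF_p[\ol{G}]$-module. A cocycle $\alpha:\ol{G}\rightarrow V$ satisfies
$$\alpha(hch^{-1}) = h\alpha(c) + (1-hch^{-1})\alpha(h).$$
So the condition $\alpha(c)\in(1-c)V$ depends only on the conjugacy class of $c$. We call $\alpha$ \emph{parabolic} if the condition holds for the classes of all entries of $\ol{Q}$. Put
$$\Delta := \sum_{q\text{ an entry of }Q}\dim\,(1-q)N.$$

\begin{lemma}\label{lemma_parabolic} For $V = N$ and for its dual $V = N^*$, the parabolic cocycles form a space of dimension at most $\Delta$. If $N$ is not central, then $\Delta\ge\dim N$.
\end{lemma}
\begin{proof} A cocycle is determined by its values on the generators $\ol{q}$, and $1-q$ has the same rank on $N$ and on $N^*$. The subspace $\sum_q(1-q)N$ is a submodule, which is nonzero if $N$ is not central.
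\end{proof}

\subsection{Pushing a block}\label{ss_pushing}

Let $F$ be the free group on symbols $e_1,\ldots,e_\rho$, one for each entry of $y$. We identify a system with the same pattern as $y$ with a homomorphism $F\rightarrow G$. Then $F$ acts on $N$ through $\ol{y}:F\rightarrow\ol{G}$. We write $\ol{w}$ for $\ol{y}(w)$, and put $K := \Ker(\ol{y})$. The lifts $z:F\rightarrow G$ of $\ol{y}$ form a torsor under $Z^1(F,N)\cong N^\rho$, with action $(\alpha\cdot z)(w) = \alpha(w)z(w)$.

For each $k$ we define a word $\lambda_k\in F$ and a linear map $A_k:N\rightarrow Z^1(F,N)$. The cocycle $A_k(\mu)$ vanishes on all generators other than $e_k$. In the following table, $\omega\in F$ is the product of the boundaries of the sites preceding the one which contains $e_k$.
$$\begin{array}{l|l|l}
e_k & \lambda_k & A_k(\mu)(e_k)\\ \hline
\text{a puncture } c & \omega c\omega^{-1} & (1-c)\omega^{-1}\mu\\
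\text{the entry $a$ of a handle } (a,b) & \omega aba^{-1}\omega^{-1} & \omega^{-1}\mu\\
\text{the entry $b$ of a handle } (a,b) & \omega[a,b]a^{-1}\omega^{-1} & a^{-1}\omega^{-1}\mu
\end{array}$$
The words $aba^{-1}$ and $[a,b]a^{-1}$ are the conjugates of $b$ and $a^{-1}$ by $ab$, so they generate $\langle a,b\rangle$. By induction along the sites, the $\lambda_k$ generate $F$. Hence they form a basis.

Let $\Omega$ be the finite set of pairs $(h,z)$, where $h\in G$ and $z$ lifts $\ol{y}$. Such a pair stands for the system $(\la{h}u)z$. Define an action of $F$ on $\Omega$ by
\begin{equation}\label{eq_push}
\lambda_k(h,z) := (z'(\lambda_k)h,\,z'),\qquad z' := A_k(\ol{h}\nu)\cdot z.
\end{equation}
This is invertible, since $h$ and then $z$ can be recovered from the right side. The element $\ol{h}\nu\in N$ is the boundary of $\la{h}u$.

\begin{lemma}\label{lemma_push} All pairs in the $F$-orbit of $(1,y)$ stand for systems equivalent to $uy$.
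\end{lemma}
\begin{proof} Pass the block under the sites preceding $e_k$, so that its boundary becomes $\omega^{-1}\ol{h}\nu$. Pass the next site using (M1), (M3) or (M4), according to the row of the table. This changes only the entry $e_k$, by the amount shown. Now pass the block back under all these sites. Altogether it has been conjugated by $z'(\lambda_k)$.
\end{proof}

Let $Z := \bigoplus_k A_k(N)$. It consists of the cocycles $\alpha$ with $\alpha(c)\in(1-c)N$ for every puncture symbol $c$. Define linear maps $A_w:N\rightarrow Z$, for $w\in F$, by
$$A_{\lambda_k} = A_k,\qquad A_{w_1w_2} = A_{w_1}\circ\ol{w}_2 + A_{w_2}.$$

\begin{lemma}\label{lemma_formula} For $w\in F$ and $(h,z)\in\Omega$ we have
$$w(h,z) = \big(\tau\,z(w)\,h,\ A_w(\ol{h}\nu)\cdot z\big),$$
where $\tau\in N$ depends only on $w$ and $\ol{h}$.
\end{lemma}
\begin{proof} For $w = \lambda_k^{\pm1}$ this follows from \eqref{eq_push}. Suppose it holds for $w_1$ and $w_2$, and put $\alpha = A_{w_2}(\ol{h}\nu)$. The first coordinate of $w_1w_2(h,z)$ is
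$$\tau_1\,(\alpha\cdot z)(w_1)\,\tau_2\,z(w_2)\,h = \big(\tau_1+\alpha(w_1)+\ol{w}_1\tau_2\big)\,z(w_1w_2)\,h,$$
which has the required form. The second is $(A_{w_1}(\ol{w}_2\ol{h}\nu)+\alpha)\cdot z$.
\end{proof}

For $w\in K$, write $w(1,y) = (f(w),\alpha_w\cdot y)$. Then $f(w)\in N$, and $w\mapsto\alpha_w = A_w(\nu)$ is a homomorphism $K\rightarrow Z$. The computation just made shows that $f$ is quadratic:
\begin{equation}\label{eq_quadratic}
f(w_1w_2) = f(w_1)+f(w_2)+\alpha_{w_2}(w_1)\qquad(w_1,w_2\in K).
\end{equation}

\begin{prop}\label{prop_push} Suppose that $N$ is not central, that $\nu\ne 0$, and that $y$ has type at least $5\delta$. Let $\ell:Z\rightarrow N$ be linear, let $\mu_0\in N$, and let $z^*$ be any lift of $\ol{y}$. Then there is $w\in K$ such that
$$f(w) = \ell(\alpha_w)+\mu_0\qquad\text{and}\qquad \alpha_w\cdot z^* \text{ is surjective.}$$
\end{prop}
\begin{proof} Let $U := \{\alpha_w : w\in K\}$, and let $Z_0\subset Z$ be the subspace of cocycles which vanish on $K$. We first show
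\begin{equation}\label{eq_ratio}
|Z_0|/|U|\le|N|^{-3}.
\end{equation}
Since $y$ has type at least $5\delta$, we have $\dim Z\ge 5\Delta$, and every color of $Q$ occurs in $y$. So the elements of $Z_0$ descend to parabolic cocycles on $\ol{G}$, and $\dim Z_0\le\Delta$.

Next let $\theta:Z\rightarrow\FF_p$ be a linear form vanishing on $U$. The map $\gamma(w) := \theta\circ A_{w^{-1}}$ is a cocycle $F\rightarrow N^*$. It determines $\theta$, because the $A_k(N)$ span $Z$. The image of $K$ under a cocycle is a submodule, and here all its members vanish on $\nu\ne 0$. As $N^*$ is irreducible, $\gamma(K) = 0$ and $\gamma$ descends to $\ol{G}$. If $e_k$ is a puncture, then $A_k$ factors through $1-\lambda_k$, so $\gamma(\lambda_k^{-1})\in(1-\lambda_k^{-1})N^*$. It follows that $\gamma(\lambda_k)\in(1-\lambda_k)N^*$, and $\gamma$ is parabolic. By Lemma \ref{lemma_parabolic}, $U$ has codimension at most $\Delta$ in $Z$. Thus $\dim U-\dim Z_0\ge 3\Delta\ge 3\dim N$, which is \eqref{eq_ratio}.

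Choose $w$ uniformly at random in a finite quotient of $K$ through which both the action on $\Omega$ and the map to $K/[K,K]K^p$ factor. Then $\alpha_w$ is uniform in $U$. The function $f_1(w) := f(w)-\ell(\alpha_w)$ also satisfies \eqref{eq_quadratic}. For a nontrivial character $\chi$ of $N$, this gives
$$\big|\mathbb{E}_w\,\chi(f_1(w))\big|^2 = \mathbb{E}_{w_1,w_2}\,\chi\big(f_1(w_1w_2)-f_1(w_1)\big) \le \mathbb{E}_{w_2}\big|\mathbb{E}_{w_1}\,\chi(\alpha_{w_2}(w_1))\big|.$$
On $K$ the cocycle $\alpha_{w_2}$ is a homomorphism with image $0$ or $N$. So the inner average vanishes unless $\alpha_{w_2}\in Z_0$, and by \eqref{eq_ratio} the right side is at most $|N|^{-3}$. By Fourier inversion, the probability that $f_1(w) = \mu_0$ is at least
$$|N|^{-1}\big(1-(|N|-1)|N|^{-3/2}\big) > |N|^{-2}.$$

Finally, the image of a lift of $\ol{y}$ meets $N$ in a normal subgroup of $G$. So a lift which is not surjective is trivial on $K$, and two such lifts differ by a cocycle vanishing on $K$. Hence the $\alpha\in Z$ for which $\alpha\cdot z^*$ is not surjective lie in a single coset of $Z_0$. By \eqref{eq_ratio}, $\alpha_w$ is one of them with probability at most $|N|^{-3}$. Some $w$ therefore satisfies both conditions.
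\end{proof}

\subsection{Correcting one entry}

Write $u = (u_1,\ldots,u_s)$. Let $t$ be a puncture of the same color as $u_j$, with $t\equiv u_j$ modulo $N$. A \emph{$(j,t)$-modification} of $u$ is a block
$$u' = (u_1,\ldots,u_{j-1},t,u'_{j+1},\ldots,u'_s)$$
which has the same colors as $u$ and is congruent to $u$ modulo $N$.

\begin{lemma}\label{lemma_exchange} Put $t^* := t^{-1}u_jt$. Then $ut\sim u't^*$ for some $(j,t)$-modification $u'$. If $u$ is neutral and $t\ne u_j$, then $u'$ is not neutral.
\end{lemma}
\begin{proof} Pass $t$ to the left over $u_s,\ldots,u_j$. This turns $u_j$ into $t^*$. Now pass $t^*$ to the right end, over the remaining entries. In total these have been conjugated by $t^*t^{-1} = t^{-1}u_j\in N$. The last claim follows from $\partial u\cdot t = \partial u'\cdot t^*$.
\end{proof}

\begin{prop}\label{prop_correct} Assume \eqref{eq_setting}. Suppose that $N$ is not central, that $u$ is not neutral, that $y$ has type at least $5\delta$, and that the color of $u_j$ occurs in $y$. Then $uy\sim(\la{h}u')y'$ for some $h\in G$, some $(j,t)$-modification $u'$, and some generating system $y'$.
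\end{prop}
\begin{proof} After moves within $y$, its first site is a puncture $c$ of the same color as $t$. So $c$ is conjugate to $t$ in $G$. By Lemmas \ref{lemma_push} and \ref{lemma_formula}, we can conjugate $u$ by an element in any prescribed coset of $N$, while $c$ only changes by conjugation by $N$. After replacing $u$ and $t$ by their conjugates, we may thus assume that $c = \la{\mu_0}t$ with $\mu_0\in N$.

Choose a linear map $\ell:Z\rightarrow N$ with $\alpha(e_1) = (1-c)\ell(\alpha)$ for all $\alpha\in Z$. Then, for any lift $z$ of $\ol{y}$, the first entry of $\alpha\cdot z$ is the conjugate of the first entry of $z$ by $\ell(\alpha)$. Let $z^*$ be obtained from $y$ by replacing $c$ with $\la{\mu_0}t^*$. Take $w$ as in Proposition \ref{prop_push}, and put $h := f(w) = \ell(\alpha_w)+\mu_0$.

We have $uy\sim(\la{h}u)(\alpha_w\cdot y)$, and the first entry of $\alpha_w\cdot y$ is $\la{h}t$. Lemma \ref{lemma_exchange} replaces $\la{h}u$ by $\la{h}u'$, and replaces this entry by $\la{h}t^*$. The system following $\la{h}u'$ is then $\alpha_w\cdot z^*$, which is generating.
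\end{proof}

\section{Main Results}

Throughout \S\S\ref{ss_split}--\ref{ss_finite} we put
$$m := \max\big(5,[G:\Rad(G)]\big).$$

\subsection{Splitting off a copy of $Q$}\label{ss_split}

\begin{prop}\label{prop_split} Every generating system $x$ of type at least $(m+1)\delta$ is equivalent to $Qy$ for some generating system $y$.
\end{prop}
\begin{proof} We induct on the order of $\Rad(G)$.

Suppose first that $\Rad(G) = 1$, so that $m\ge|G|$. Here we use the classical pigeonhole argument to split off the entries of $Q$ one at a time. Let $q\in C_i$ be the next entry, and let $o$ be its order. The remaining system is generating, and has more than $m\ge|G|\ge o|C_i|$ punctures of color $i$. So $o+1$ of them are equal to the same element $c$. Pass these over the other sites to the front. The first $o$ form a neutral block, and the rest of the system still generates $G$. By Lemma \ref{lemma_neutral} we can replace this block by $o$ copies of $q$. The first copy is the required entry, and it is followed by a generating system.

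Now suppose that $\Rad(G)\ne 1$, and let $N\subset\Rad(G)$ be a minimal normal subgroup of $G$. It is abelian, and $\ol{G} = G/N$ has the same constant $m$. By induction $x\sim uy$, where $\ol{u} = \ol{Q}$ with matching colors, $\ol{y}$ generates $\ol{G}$, and $y$ has type at least $m\delta\ge 5\delta$. In particular \eqref{eq_setting} holds. All the steps below preserve \eqref{eq_setting} and the type of $y$.

Write $Q = (q_1,\ldots,q_s)$. Say that $u$ is \emph{$j$-correct} if, for some $h\in G$, it is congruent to $\la{h}Q$ modulo $N$ and equal to it in the first $j$ entries. At present $u$ is $0$-correct. If $u$ is $(j-1)$-correct with conjugating element $h$, and $t := \la{h}q_j$, then any conjugate of a $(j,t)$-modification of $u$ is $j$-correct. If $t = u_j$, then $u$ is already $j$-correct.

Suppose that we are able to conjugate $u$ by an arbitrary element of $G$ without changing the punctures of $y$. Then we can bring a puncture of the color of $t$ to the front of $y$, conjugate $u$ and $t$ so that $t$ equals this puncture, and apply Lemma \ref{lemma_exchange}. We call this a \emph{direct exchange}.

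\medskip
\emph{Case 1: $N$ is central.} The pushes of \S\ref{ss_pushing} do not change the punctures of $y$. They conjugate $u$ by an element in any prescribed coset of $N$, which amounts to conjugating by any element of $G$. So direct exchanges make $u$ $s$-correct. We claim that $H := \langle y\rangle$ is then equal to $G$. Since $HN = G$ and $N$ is central, $H$ is normal. It meets the class of every entry of $Q$, so it contains $Q$, and $H = G$.

\medskip
\emph{Case 2: $N$ is not central.} We first arrange that
\begin{equation}\label{eq_star}
\partial u\ne 1\qquad\text{or}\qquad\langle y\rangle = G.
\end{equation}
If this fails, then $u$ is neutral and $H := \langle y\rangle$ is a proper subgroup with $HN = G$. As $x$ is generating, some $u_j$ lies outside $H$. Bring a puncture $c$ of the same color to the front of $y$. Using Lemma \ref{lemma_neutral}, conjugate $u$ by an element of $H$ so that $u_j\equiv c$ modulo $N$. We still have $u_j\notin H$, so $u_j\ne c$. Lemma \ref{lemma_exchange} now produces a $0$-correct block which is not neutral.

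Next suppose that \eqref{eq_star} holds and that $u$ is $(j-1)$-correct, with $u_j\ne t$. If $\partial u\ne 1$, then Proposition \ref{prop_correct} makes $u$ $j$-correct and $y$ generating. If $\partial u = 1$, then $y$ is generating, so Lemma \ref{lemma_neutral} allows a direct exchange. This makes $u$ $j$-correct and not neutral. Either way \eqref{eq_star} is preserved. In the end $u$ is $s$-correct, hence neutral, and \eqref{eq_star} says that $y$ is generating.

\medskip
In both cases $x\sim(\la{h}Q)y$ with $y$ generating, and Lemma \ref{lemma_neutral} removes $h$.
\end{proof}

\subsection{Cancellation}

By a \emph{disc} in a surface with colored marked points we mean an embedded closed disc in the interior, whose boundary avoids the marked points. Its type counts the marked points of each color that it contains. The proof of the next lemma follows a method of Putman \cite{Put08}.

\begin{lemma}\label{lemma_chain} Let $\tau\ne 0$, and suppose that the marked points of $\Sigma$ have type at least $3\tau$. For any two discs $R,R'$ of type $\tau$ there are discs $R = R_0,R_1,\ldots,R_L$ of type $\tau$, such that consecutive discs are disjoint and $R_L$ is isotopic to $R'$ relative to the marked points.
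\end{lemma}
\begin{proof} Being joined by such a chain is an equivalence relation on isotopy classes of discs of type $\tau$. The color-preserving braid group $B$ of $\Sigma$ respects this relation and is transitive on these isotopy classes.

Place the marked points on a segment, in such a way that thin neighborhoods $E_1,E_2,E_3$ of three disjoint subintervals have type $\tau$. The group $B$ is generated by the following elements:
\begin{itemize}
\item full twists of two points, and half twists of two points of the same color, along arcs lying above the segment;
\item pushes of a single point around a handle, along loops which meet the segment only at that point.
\end{itemize}
The support of such a generator $\beta$ meets at most two of the $E_j$, so $\beta E_j = E_j$ for some $j$. Now $E_1$ is joined to $E_j = \beta E_j$, which is joined to $\beta E_1$. It follows that $E_1$ is joined to all its translates by $B$.
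\end{proof}

\begin{prop}\label{prop_cancel} Let $y$ be a system of type at least $(3m+5)\delta$. If $Q^4y\sim Q^4y'$, then $Q^3y\sim Q^3y'$.
\end{prop}
\begin{proof} Consider a homomorphism $\varphi:\pi_1(\Sigma-P)\rightarrow G$ and a disc $D$. Choosing a geometric basis which begins with one for $D$, we obtain a system $uz$. The block $u$ is well defined up to equivalence and conjugation, and we call it the monodromy of $D$. Conversely, every way of writing a system of $\varphi$ as $uz$ comes from a disc. If $u$ is neutral, then erasing the marked points in $D$ gives a homomorphism on $\pi_1(\Sigma-(P\setminus D))$ with system $z$. So the equivalence class of $z$ depends only on the isotopy class of $D$. We call it the \emph{remainder} of $D$.

Put $T := Q^4$, and call $D$ a \emph{$T$-disc} if its monodromy is $T$. We claim:
\begin{quote}
$(*)$ Two disjoint $T$-discs have the same remainder, provided that some disc disjoint from both has monodromy $Q$.
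\end{quote}
Indeed, erasing both discs leaves a generating system $z$. Each of the two remainders has the form $(\la{h}T)z$, which is equivalent to $Tz$ by Lemma \ref{lemma_neutral}.

By hypothesis, the surface carrying $Ty$ contains $T$-discs $D$ and $D'$ with remainders $y$ and $y'$. Take its boundary connected sum with a disc carrying $Q^3$. The resulting surface $\Sigma$ contains three disjoint \emph{reserved} discs with monodromy $Q$, all disjoint from $D$ and $D'$. In $\Sigma$ the remainders of $D$ and $D'$ are $Q^3y$ and $Q^3y'$.

Call a disc \emph{large} if it contains one reserved disc in its interior, is disjoint from the other two, and contains further marked points of type exactly $(m+3)\delta$. The monodromy of a large disc is generating and has type $(m+4)\delta$. Applying Proposition \ref{prop_split} four times, we see that every large disc contains a $T$-disc.

Collapse the reserved discs to three points of a new color. The large discs become the discs of type $\tau = (1,(m+3)\delta)$. The other marked points have type at least $(3m+9)\delta$, so Lemma \ref{lemma_chain} applies. There is a large disc disjoint from $D$, and another disjoint from $D'$. After an isotopy of $D'$, we obtain a sequence
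$$D,\ R_0,\ R_1,\ \ldots,\ R_L,\ D'$$
in which the $R_k$ are large and consecutive terms are disjoint. Any two consecutive terms miss one of the reserved discs. Choose a $T$-disc inside each $R_k$. By $(*)$, the remainder is constant along the resulting sequence of $T$-discs. Hence $Q^3y\sim Q^3y'$.
\end{proof}

\subsection{The classification}

\begin{thm}\label{thm_main} Let $G$ be a finite group with distinct nontrivial conjugacy classes $C_1,\ldots,C_r$. Suppose that there is a neutral generating block of type $\delta$. Let $g\ge 0$, and let $n$ be a type with all $n_i\ge 1$ and
$$n\ge(3m+8)\,\delta,\qquad m = \max\big(5,[G:\Rad(G)]\big).$$
Then $\inv$ is a bijection from the equivalence classes of generating systems of genus $g$ and type $n$ to $\mathcal{I}(n)$. For solvable $G$, the condition on $n$ is $n\ge 23\delta$.
\end{thm}
\begin{proof} Let $x,x'$ be two such systems with the same invariant. By Proposition \ref{prop_split} we have $x\sim Q^3y$ and $x'\sim Q^3y'$. The systems $y,y'$ have the same invariant and the same type $n-3\delta\ge(3m+5)\delta$, in which every color occurs. By Proposition \ref{prop_stable}(a), $Q^ky\sim Q^ky'$ for some $k\ge 3$. If $k\ge 4$, then Proposition \ref{prop_cancel}, applied to $Q^{k-4}y$ and $Q^{k-4}y'$, allows us to replace $k$ by $k-1$. So we may take $k = 3$, and $x\sim x'$.

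Now let $\gamma\in\mathcal{I}(n)$. Proposition \ref{prop_stable}(b) gives a generating system of type $n+k\delta$ with invariant $\inv(Q)^k\gamma$. By Proposition \ref{prop_split} it is equivalent to $Q^kx$, where $x$ is generating of type $n$. Then $\inv(x) = \gamma$.
\end{proof}

\begin{remark} The index $[G:\Rad(G)]$ enters only through the pigeonhole argument for $G/\Rad(G)$. The proof works with any $m\ge 5$ for which Proposition \ref{prop_split} holds in that quotient. We do not know the best dependence on $G/\Rad(G)$.
\end{remark}

\begin{example}\label{ex_sharp} Let $p$ be an odd prime, let $d\ge 2$ be even, and let $G = \FF_p^d\rtimes\{\pm1\}$, with its unique class of involutions. A connected $G$-cover of $\PP^1$ with $2k+2$ such branch points comes from a surjection onto $\FF_p^d$ from the first homology of a hyperelliptic curve of genus $k$. So we may take $\delta = d+2$. The lifting invariant is the image of the intersection form in $H_2(G,C) = \bigwedge^2\FF_p^d$. It vanishes only if the dual of $\FF_p^d$ embeds in the cohomology as an isotropic subspace, which requires $2k+2\ge 2d+2$. Letting $d$ grow, we see that 23 cannot be replaced by any constant less than 2.
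\end{example}

\subsection{Geometric consequences at finite level}\label{ss_finite}

\begin{cor}\label{cor_hurwitz} Keep the hypotheses of Theorem \ref{thm_main}, and assume that $\sum n_i[C_i] = 0$ in $G^\ab$. Let $X$ be a smooth projective complex curve of genus $g$.
\begin{itemize}
\item[(a)] The lifting invariant is a bijection $\pi_0(\Hur(X,n))\rightarrow H_2(G,C)$. The same is true for the Hurwitz space in which $X$ varies over all curves of genus $g$.
\item[(b)] Suppose that $X$ is defined over a field $k\subset\CC$, and let $e := |\wt{G}_C|$. Then every automorphism of $\CC$ over $k(\mu_e)$ preserves each component of $\Hur(X,n)$.
\end{itemize}
\end{cor}
\begin{proof} Let $\Sigma$ be the complement of an open disc in $X$. Its braid group surjects onto that of $X$. So the components of $\Hur(X,n)$ are the equivalence classes of generating systems $x$ with $\partial x = 1$, taken up to simultaneous conjugation. These are the systems whose invariant lies in $H_2(G,C)\subset\mathcal{I}(n)$. This subgroup is central, so conjugation does not change the invariant, and the first claim in (a) follows from Theorem \ref{thm_main}. The second follows because mapping classes preserve the invariant.

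A cover has invariant $\gamma$ if and only if it is the quotient of a $\wt{G}_C$-cover which has local monodromy in the $\wt{C}_i$ at the branch points, and $\gamma^{-1}$ at one additional point. An automorphism of $\CC$ which fixes $\mu_e$ preserves the local monodromy classes of $\wt{G}_C$-covers, by the branch cycle argument \cite{FV91}. So it preserves the invariant, and (b) follows from (a).
\end{proof}

If $G$ is generated by nontrivial elements $s_1,\ldots,s_d$, we may take $Q = (s_1,s_1^{-1},\ldots,s_d,s_d^{-1})$. This gives the numbers $46d$ and $92$ of the introduction.

\subsection{Geometric consequences at infinite level}\label{ss_infinite}

The definitions of \S\ref{ss_systems} make sense for a profinite group $G$, with generation understood topologically.

\begin{cor}\label{cor_profinite} Let $G$ be a profinite group with an open normal prosolvable subgroup of index $b$, and let $C_1,\ldots,C_r$ be distinct nontrivial conjugacy classes. Suppose that there is a neutral generating block of type $\delta$. Let $x,x'$ be generating systems of the same genus and the same type $n$, with all $n_i\ge 1$ and $n\ge(3\max(5,b)+8)\delta$. Then $x'$ is a limit of systems equivalent to $x$ if and only if their images in $G/U$ have the same lifting invariant for all sufficiently small open normal subgroups $U$.
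\end{cor}
\begin{proof} Conjugacy classes are compact, so the $C_i$ remain distinct and nontrivial modulo any sufficiently small $U$. The radical of $G/U$ has index at most $b$. Since equivalences lift, $x'$ is a limit of systems equivalent to $x$ exactly when the two are equivalent in every $G/U$. Now apply Theorem \ref{thm_main}.
\end{proof}

\begin{example} Let $G$ be the free prosolvable group on $s_1,\ldots,s_d$, with the $2d$ classes of the $s_i^{\pm1}$. Any surjection onto a finite group $H$ lifts to the solvable group $\wt{H}_C$. If we use this lift to choose the $\wt{C}_i$, the invariant of $x$ in $H$ is simply the image of $\partial x$. Hence, once each class occurs at least 23 times, every braid orbit is dense in the set of generating systems with the given genus, type and boundary.
\end{example}

\subsection{Metabelian covers of an elliptic curve}

Let $F_2$ be free on $x,y$, and let $\what{M}$ be its maximal pro-metabelian quotient, with abelianization $\what{A}\cong\what{\ZZ}^2$. We use two results of Chen and Deligne \cite[\S4.1, \S5.2]{CD17}. First, $\what{M}'$ is a free module of rank one over the completed group ring of $\what{A}$, with basis $[x,y]$. Second, an automorphism of $\what{M}$ which fixes $[x,y]$ lies, modulo inner automorphisms, in the closure of $\SL_2(\ZZ)\subset\operatorname{Out}(F_2)$.

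\begin{thm}\label{thm_metabelian} Let $G$ be a finite metabelian group with Schur cover $\wt{G}$, and let $\varphi,\varphi':F_2\rightarrow G$ be surjections. Their conjugacy classes lie in the same $\SL_2(\ZZ)$-orbit if and only if the commutators of lifts of $(\varphi(x),\varphi(y))$ and of $(\varphi'(x),\varphi'(y))$ are conjugate in $\wt{G}$.
\end{thm}
\begin{proof} The condition is necessary because $\SL_2(\ZZ)$ preserves the conjugacy class of $[x,y]$. For the converse, conjugate $\varphi'$ so that the two lifted commutators are equal. Let $R$ be the kernel of $\varphi:\what{M}\rightarrow G$. By Gasch\"utz's lemma there are generators $x',y'$ of $\what{M}$ with $\varphi(x') = \varphi'(x)$ and $\varphi(y') = \varphi'(y)$. A relation among commutators which holds in a Schur cover holds in every central extension of $G$. Hence $[x',y']\equiv[x,y]$ modulo $[R,\what{M}]$. We will multiply $x'$ and $y'$ by elements of $R$ so that equality holds.

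Put $I := R\cap\what{M}'$ and $L := R/I\subset\what{A}$, and let $W := [R,\what{M}]/[I,\what{M}]$. Modulo $[I,\what{M}]$, the group $I$ is central and contains $[R,\what{M}]$. So the commutator induces a bilinear pairing $\langle\,,\rangle:L\times\what{A}\rightarrow W$, which is alternating on $L$ and whose image generates $W$. Let $a,b$ be the images of $x',y'$ in $\what{A}$. For $r,s\in R$ we have
$$[rx',sy']\equiv[x',y']+\Phi(r,s)\mod[I,\what{M}],\qquad\Phi(r,s) := \langle r,b\rangle-\langle s,a\rangle+\langle r,s\rangle.$$

We check that $\Phi:L^2\rightarrow W$ is surjective, one prime $p$ at a time. Its linear part is surjective. If $L_p\subset p\what{A}_p$, then $\langle L_p,L_p\rangle\subset pW_p$, and $\Phi$ is surjective by successive approximation. Otherwise some $\ell\in L_p$ forms a basis of $\what{A}_p$ together with $a$ or $b$, say with $b$. Then $L_p$ is spanned by $\ell$ and some $kb$, and $\langle kb,\ell\rangle = -k\langle\ell,b\rangle$. So $W_p = \langle L_p,b\rangle = \Phi(L_p,0)$.

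We may thus replace $x',y'$ by lifts with $[x',y']\equiv[x,y]$ modulo $[I,\what{M}]$. Their images $a,b$ still form a basis of $\what{A}$, since $[x',y']$ generates $\what{M}'/[\what{M}',\what{M}]\cong\bigwedge^2\what{A}$. Therefore $[I,\what{M}] = (1-b)I+(a-1)I$. For $r,s\in I$ we have
$$[rx',sy'] = [x',y']+(1-b)r+(a-1)s,$$
so a second replacement gives $[x',y'] = [x,y]$.

The closed subgroup generated by $x',y'$ surjects onto $\what{A}$ and contains $[x,y]$, so it is all of $\what{M}$. Thus $(x,y)\mapsto(x',y')$ defines an automorphism $\gamma$ which fixes $[x,y]$ and satisfies $\varphi' = \varphi\circ\gamma$. Its outer class lies in the closure of $\SL_2(\ZZ)$, which has the same orbits as $\SL_2(\ZZ)$ on the finite set of conjugacy classes of surjections onto $G$.
\end{proof}

\end{document}
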